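\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\numberwithin{equation}{section}
\newcommand{\h}{\hbar}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fr}{\mathfrak r}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\sN}{\mathsf N}
\newcommand{\sv}{\mathsf v}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\title[Schr\"odinger equation on rank one spaces]{Full support, escape of mass and controllability on locally symmetric spaces of negative curvature}
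\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Semiclassical measures have full support on every compact locally symmetric space of negative curvature: real, complex, quaternionic or octonionic. The Schr\"odinger equation is therefore controllable from any open set in any time. On every such space of finite volume, arithmetic or not, eigenfunctions cannot escape entirely into the cusps.
\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a connected locally symmetric manifold of negative curvature and finite volume. It is covered by a real, complex or quaternionic hyperbolic space, or by the Cayley plane. We ask whether a high frequency solution of $i\partial_t\psi=-\frac12\Delta\psi$ can be small on a fixed open set.

The question reduces to one about stationary states. By a \emph{quasimode} we mean a sequence $(\psi_\h)_{\h\to0}$ of unit vectors in the closed span of the $L^2$ eigenfunctions such that
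\begin{equation}\label{e:qm}
\|(\h^2\Delta+1)\psi_\h\|=o(\h/|\log\h|).
\end{equation}
Along a subsequence, $\langle\Op_\h(a)\psi_\h,\psi_\h\rangle\to\mu(a)$ for all $a\in C_c^\infty(T^*M)$. The \emph{semiclassical measure} $\mu$ is carried by $S^*M$ and is invariant under the geodesic flow. Its mass is $1$ if $M$ is compact, and at most $1$ otherwise.

Anantharaman and Rivi\`ere \cite{AR} used the entropy bounds of \cite{A,AN} to control the Schr\"odinger equation on compact manifolds of constant negative curvature. They assumed that the geodesics missing the control region form a set of dimension less than $\dim M$, and they asked for more situations where this holds. We show that no assumption on the control region is needed, on any compact locally symmetric space of negative curvature. The same argument limits the loss of mass in cusps.

\section{Statement of the results}

\subsection{Support of semiclassical measures}
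Let $\mu$ be the semiclassical measure of a quasimode.

\begin{theo}\label{t:support}
If $M$ is compact, or is a surface of finite area, then $\supp\mu=S^*M$.
\end{theo}

Hence each nonempty open set $\Omega\subset M$ has a constant $c_\Omega>0$ with $\|\psi\|_{L^2(\Omega)}\ge c_\Omega\|\psi\|$ for all eigenfunctions $\psi$. The main obstacle is concentration on totally geodesic submanifolds. We exclude it even when their union is dense.

\begin{theo}\label{t:geod}
If $M$ is compact, then $\mu(\bigcup_NS^*N)<1$, where $N$ runs over all proper closed immersed totally geodesic submanifolds.
\end{theo}

\subsection{Escape of mass}
\begin{theo}\label{t:escape}
For every $M$ of finite volume, $\mu\ne0$. Thus there are a compact set $M_0\subset M$ and $c>0$ such that $\|\psi\|_{L^2(M_0)}\ge c\|\psi\|$ for all $L^2$ eigenfunctions $\psi$.
\end{theo}

\subsection{Application to controllability}
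\begin{theo}\label{t:obs}
Let $M$ be compact, $\Omega\subset M$ open and nonempty, and $t_0>0$. There is $C$ such that
$$\|\psi\|^2_{L^2(M)}\le C\int_0^{t_0}\|e^{it\Delta/2}\psi\|^2_{L^2(\Omega)}\,dt\qquad\text{for all }\psi\in L^2(M).$$
\end{theo}
By duality, any state can be steered to any other in time $t_0$ by an $L^2$ control supported in $\Omega$.

\subsection{Comments}
For compact hyperbolic surfaces, Theorems \ref{t:support} and \ref{t:obs} are due to Dyatlov--Jin \cite{DJ} and Jin \cite{J}. They were extended to surfaces of variable curvature in \cite{DJN}. In higher dimension, Athreya--Dyatlov--Miller \cite{ADM} (complex case) and Kim--Miller \cite{KM} (real case) proved that $\supp\mu$ contains $S^*N$ for some totally geodesic $N$, possibly $M$ itself. Theorem \ref{t:support} proves Conjecture 1.4 of \cite{ADM}, and their Conjecture 1.1 for all locally symmetric spaces. The analogues of Theorems \ref{t:support} and \ref{t:geod} fail for cat maps \cite{Ki}. We know of no earlier version of Theorem \ref{t:escape} that does not use Hecke operators. For Hecke eigenfunctions on the modular surface, Soundararajan \cite{So} proved that no mass at all escapes.

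Our constants are not effective. We do not treat general variable curvature or quantum unique ergodicity.

We compare the orbit at two times $\frac12|\log\h|$ apart, where the fast stable and fast unstable coordinates are Fourier dual. Working in the fast directions comes from \cite{DJe,ADM}, and the use of Ratner's theorem from \cite{ADM,KM}. Away from totally geodesic submanifolds we combine a multiplier theorem with quasi-analyticity, as in \cite{BD,Co}. What remains is a state whose orbits make long excursions near such submanifolds or into the cusps. An excursion is thin in the unstable direction during its first half, and thin in the stable direction during its second half. This puts the uncertainty principle exactly at its critical volume.

We get past this threshold by additive energy, a tool introduced in this context by Dyatlov--Zahl \cite{DZ}. The closest result is the nonlinear uncertainty principle of Cohen--Dyatlov \cite{CD}. Here the first half of the excursion provides a M\"obius parameter over which one can average, and the energy estimate becomes elementary.

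\subsection*{Organization of the paper}
Section \ref{s:dyn} contains the geometry and Section \ref{s:model} the quantum model. Theorems \ref{t:support}--\ref{t:escape} are proved together in Sections \ref{s:one} and \ref{s:two}. Appendix \ref{s:obs} deduces Theorem \ref{t:obs}, and Appendix \ref{s:fourier} collects the Fourier analysis.

\section{Dynamical systems background}\label{s:dyn}

\subsection{Notation}
After passing to a finite cover, $M=\Gamma\backslash G/K$ with $G$ connected, simple and of rank one. Put $X=\Gamma\backslash G$. Then $S^*M=X/K_0$ with $K_0$ compact, and the geodesic flow is $z\mapsto za_t$. Scale the metric so that the minimal curvature is $-4$. Then
$$\fg=\fg_{-2}\oplus\fg_{-1}\oplus\fg_0\oplus\fg_1\oplus\fg_2,\qquad \Ad(a_{-t})=e^{jt}\ \text{ on }\fg_j .$$
The \emph{fast} spaces $\fg_{\pm2}$ have dimension $p$. The \emph{slow} spaces $\fg_{\pm1}$ vanish in the real case. We write
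$$x=(w,s)\in\fn=\fg_1\oplus\fg_2,\qquad \xi=(\omega,\eta)\in\bar\fn=\fg_{-1}\oplus\fg_{-2},\qquad u_x=\exp x,\quad u_\xi=\exp\xi .$$
Let $H$ be the group generated by the $u_s$ and the $u_\eta$, and let $\nabla_j$ be the derivative along $\fg_j$. If $\Theta$ is the Cartan involution, the maps $J_sw=[s,\Theta w]$ satisfy
\begin{equation}\label{e:Htype}
|J_sw|=c|s||w|,\qquad [w,J_sw]=c'|w|^2s,
\end{equation}
with $c,c'\neq0$ \cite{CDKR}. Each statement below has a \emph{mirror} version, obtained by reversing time and exchanging $\fg_j$ with $\fg_{-j}$.

\subsection{Totally geodesic submanifolds}
When $M$ is compact, $N$ denotes a proper closed immersed totally geodesic submanifold, and $Z_N\subset X$ is the preimage of $S^*N$. There are countably many such $N$.

\begin{lemm}\label{l:ratner}
Let $\cK\ne X$ be closed and invariant under $a_t$ and $K_0$. Suppose that $M$ is compact and $z$ lies in no $Z_N\subset\cK$, or that $M$ is a surface. Then $\{\tau\in\R:zu_{\tau e}\in\cK\}$ is a null set for every nonzero $e$ in $\fg_2$ or $\fg_{-2}$.
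\end{lemm}
\begin{proof}
The vectors $e,\Theta e$ generate a group $H_e\ni a_t$ locally isomorphic to $SL_2(\R)$. By Ratner's theorem \cite{Ra}, $\overline{zH_e}$ is an orbit $zL_0$ of finite volume. By Shah's theorem \cite{Sh}, the expanding translates of any absolutely continuous probability measure on the line $zu_{\R e}$ converge to the invariant measure on $zL_0$. So if our set is not null, then $zL_0\subset\cK$. The group $L_0$ fixes no point at infinity, hence is reductive, and its orbit through the axis of $a_t$ is totally geodesic. Thus $zL_0K_0$ is $X$ or some $Z_N\subset \cK$, a contradiction.
\end{proof}

A \emph{sheet} of $N$ is the preimage $V\subset G$ of $S^*\tilde N$, for a lift $\tilde N$ of $N$. The sheets of $N$ form a locally finite family. For $g_0\in V$, let $\fl=\bigoplus\fl_j$ be the Lie algebra of the stabilizer of $g_0^{-1}\tilde N$. For $j\ne0$, let $P_j$ be the orthogonal projection of $\fg_j$ onto $\fr_j=\fg_j\ominus\fl_j$. Points near $V$ are written uniquely as $g=g_0\exp(\sum r_j)$ with $g_0\in V$ and $r_j\in\fr_j$. Put
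$$\rho_\pm=\max(|r_{\pm1}|,|r_{\pm2}|^{1/2}),\qquad\rho=\max(\rho_+,\rho_-).$$
We scale the norms so that these coordinates are valid for $\rho\le10$. Then $\rho_\pm(ga_t)=e^{\pm t}\rho_\pm(g)$. We call $N$ and its sheets \emph{full} if $\fl_2=\fg_2$, and \emph{partial} otherwise.

\begin{lemm}\label{l:partial}
Let $V$ be a sheet.

{\rm(a)} Let $g=g_0u_\xi k$ with $g_0\in V$, $\xi$ bounded and $k=1+O(R^{-3})$, where $R\ge1$. If $|\eta|\le R$ and $gu_\eta$ is at bounded distance from $V$, then $\dist(\eta,\fl_{-2})\le C$.

{\rm(b)} Suppose $g$ is at bounded distance from $V$, and $ga_{-t}$ is at distance $\asymp1$ from $V$ for some $0\le t\le\alpha$. For every unit $e\in\fg_2$, the set of $|\tau|\le2$ such that $gu_{\tau e}a_\ell$ is at bounded distance from $V$ has measure at most $Ce^{-c\ell+C\alpha}$.
\end{lemm}
\begin{proof}
(a) The point $gu_\eta$ is at bounded distance from $g_0u_\eta$. The horosphere $g_0\exp\bar\fn$ is orthogonal to $\tilde N$, so $u_\eta$ is at bounded distance from $\exp(\fl_{-1}\oplus\fl_{-2})$. This gives the claim.

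(b) Let $\mathbf v\in\bigwedge\fg$ represent the Lie algebra of the stabilizer of $\tilde N$, and put $\mathbf v(g)=\Ad(g)^{-1}\mathbf v$. This vector is bounded at bounded distance from $V$, and it is fixed by $a_t$ only when $g\in V$. So its nonfixed part has norm at least $ce^{-C\alpha}$. By the representation theory of $H_e$, the expanding part of $\mathbf v(gu_{\tau e})$ is then a polynomial in $\tau$ with a coefficient at least $ce^{-C\alpha}$. This polynomial is $O(e^{-\ell})$ on our set.
\end{proof}

\subsection{Excursions}\label{s:witness}
We fix a family $\cV$ of \emph{witnesses}. If $M$ is compact, they are the sheets of finitely many full $N$. Such a sheet is right $H$-invariant, and
\begin{equation}\label{e:linear}
r_{-1}(gu_s)=r_{-1}(g),\qquad r_1(gu_s)=r_1(g)+[r_{-1}(g),s].
\end{equation}
Moreover, for small $w$,
\begin{equation}\label{e:slow}
r(gu_w)=r(g)+P_1w+O\big(|w|(|r(g)|+|P_1w|)\big).
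\end{equation}
Indeed, the error is smooth, has zero differential at the origin, and vanishes both when $w=0$ and when $r(g)=P_1w=0$.

If $M$ is not compact, choose for each cusp a nonzero vector in the centre of its nilpotent Lie algebra. The witnesses are the $\Gamma$-translates $V$ of these vectors, and $\rho_\pm(g)^2$ is the norm of the $\fg_{\pm2}$ component of $\Ad(g)^{-1}V$. When $\rho_-\neq0$, the Bruhat decomposition gives $\Ad(g)^{-1}V\in\Ad(u_{(w,s)})\fg_{-2}$ for some $(w,s)$. By homogeneity,
\begin{equation}\label{e:cusp}
\rho_+\asymp\rho_-(|w|^2+|s|),\qquad\rho^2\asymp|\Ad(g)^{-1}V|.
\end{equation}

In both cases $\rho_\pm(ga_t)=e^{\pm t}\rho_\pm(g)$, and a ball of bounded radius meets $\{\rho\le1\}$ for boundedly many witnesses. Also
\begin{equation}\label{e:W}
\rho_-(gu_s)=\rho_-(g),\qquad\rho(gu_s)\le C(1+|s|)\rho(g),\qquad\rho_+(gu_s)+\rho_+(g)\ge c|s|\rho_-(g).
\end{equation}
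Put $D_V=-\log\rho$, and define the \emph{depth} $D=\max(0,\max_VD_V)$, a function on $X$. It satisfies $|\nabla_{\pm2}D|\le C$ and $|\nabla D|\le Ce^D$. Along an orbit, $D_V$ \emph{ascends} with slope $1$ while $\rho_+<\rho_-$, and then \emph{descends} with slope $-1$.

\section{A Fourier model for the quasimode}\label{s:model}

From now on $T=|\log\h|$.

\subsection{Microlocal lifts}
We use a variant of the representation-theoretic lifts of \cite{SV,NV}. Let $2q$ be the volume entropy. After discarding a term of norm $o(1)$, we have $\psi_\h=\sum c_k\varphi_k$, where the $\varphi_k$ are orthonormal eigenfunctions with eigenvalues $q^2+\lambda_k^2$ and $\lambda_k=\h^{-1}+o(1/T)$. The principal series acts on $L^2(\fn)$ by
$$\pi_\lambda(g)\phi(x)=e^{(q+i\lambda)t}\phi(x')\qquad\text{if }g^{-1}u_x\in u_{x'}a_{-t}K_0\exp\bar\fn .$$
For $g=u_\xi$ with $x,\xi$ small, we have
\begin{equation}\label{e:phase}
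t=x\cdot\xi+O(|x|^2|\xi|^2),\qquad x'=x+O(|x||\xi|),
\end{equation}
where $x\cdot\xi$ is a nondegenerate pairing of each $\fg_j$ with $\fg_{-j}$. There is no cubic term. Indeed, the part of $t$ that is linear in $\xi$ is given by the component of $\Ad(u_{-x})\xi$ along the generator $A$ of $a_t$. This is linear in $x$ because $[x,[x,A]]=0$. The same holds with $x$ and $\xi$ exchanged.

Each $\varphi_k$ is the image of the spherical vector under an isometric intertwiner $\iota_k:\pi_{\lambda_k}\to L^2(X)$. The ranges are orthogonal, so $\iota=\sum c_k\iota_k$ is an isometry.

A \emph{scale} $\sigma$ is given by $\sigma_j=e^{jt}\varsigma$ and $\sigma_{-j}=\h/\sigma_j$ for $j=1,2$, where $|t|\le T$ and $\h^{3/4}\le\varsigma\le\h^{1/4}$. For a unit Schwartz function $\phi$, let $\phi_\sigma$ be the normalized function $\phi(w/\sigma_1,s/\sigma_2)$. Define the probability measure $m_{\phi,\sigma}=|\iota\phi_\sigma|^2dz$. We write $m_\sigma$ when $\phi$ is the Gaussian $\gamma$, and $m$ when moreover all $\sigma_j=\sqrt\h$. Since $\pi_\lambda(a_t)$ is a dilation times $e^{i\lambda t}$,
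\begin{equation}\label{e:flow}
(a_t)_*m_\sigma=m_{(e^{jt}\sigma_j)}+o(|t|/T)\quad\text{in total variation}.
\end{equation}

\begin{lemm}\label{l:smooth}
Put $|f|_\sigma=\sum_{j\ne0}\sigma_j\|\nabla_jf\|_\infty$. For $|f|\le1$,
$$|m_{\phi,\sigma}(f)-m_{\sigma'}(f)|\le C_\phi T\big(|f|_\sigma+|f|_{\sigma'}+\h^{1/4}\big).$$
\end{lemm}
\begin{proof}
Rescale by $\sigma$, and let $Y$ run over an orthonormal basis of $\fg_j$. The operators $\sigma_jd\pi_{\lambda_k}(Y)$ become constant vector fields for $j>0$, and multiplications by $i$ times linear forms for $j<0$. The errors are differential operators with polynomial coefficients of size $O(\h^{1/4})$, as one sees after a dilation reducing to $\sigma_1=\sigma_2$.

Let $Q$ be the rescaled operator $\iota^*f\iota$. Integration by parts on $X$ gives
$$\operatorname{Tr}(Q[x_i,B]),\ \operatorname{Tr}(Q[\partial_i,B])=O(|f|_\sigma+\h^{1/4})$$
for every operator $B$ with Schwartz kernel. A Schwartz kernel of trace zero is a sum of such commutators, since its Weyl symbol is a divergence. This proves the lemma, without the factor $T$, when the ratios $\sigma_j/\sigma_j'$ are bounded above and below. In general, join $\log\sigma$ to $\log\sigma'$ by $O(T)$ steps and use the convexity of $|f|_\sigma$ in $\log\sigma$.
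\end{proof}

We say that $f$ is \emph{resolved} at $\sigma$ if $|f|_\sigma\le\h^c$ for some $c>0$. If $1_B\le f\le1_{B'}$ and $f$ is resolved at $\sigma$ and $\sigma'$, then $m_\sigma(B)\le m_{\sigma'}(B')+O(\h^c)$. We call this a \emph{transfer}. Our events are defined by inequalities, and each transfer relaxes their thresholds by a harmless amount.

\begin{lemm}\label{l:link}
Any vague limit $\nu$ of $m$ is invariant under $a_t$, and its projection to $S^*M$ is at most $C\mu$.
\end{lemm}
\begin{proof}
Invariance follows from \eqref{e:flow} and Lemma \ref{l:smooth}. Let $n=\dim M$. Let $k$ be the normalized wave packet on $G/K$ proportional to $e^{it/\h}\gamma((x,t)/\sqrt\h)$ at the point $u_xa_tK$, cut off near the origin. Let $k_z$ be its translate to $z\in X$. Then $\langle\varphi_l,k_z\rangle=\iota_l\tilde\phi(z)$, where $\tilde\phi$ is the integral of $\bar k$ against the translates of the spherical vector.

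The spherical vector is proportional to $e^{-(q+i\lambda)b(x)}$, where $b$ has a nondegenerate minimum at $0$. Use Taylor expansion for $|x|\le\h^{0.49}$ and nonstationary phase elsewhere. This gives $\tilde\phi=c\h^{n/2-1/4}(\phi_{\sqrt\h}+o(1))$ in $L^2$, uniformly in $l$, where $\phi$ is a fixed complex Gaussian. By Lemma \ref{l:smooth}, $\nu$ is therefore the limit of $c'\h^{1/2-n}|\langle\psi_\h,k_z\rangle|^2dz$.

By Schur's test, $\h^{1/2-n}\int_B|\langle v,k_z\rangle|^2dz\le C\|v\|^2$ for compact $B$. Apply this to $v=\Op_\h(a)\psi_\h$ with $a=1$ near the image of $B$.
\end{proof}

\subsection{Position and momentum}
Fix a small $\eps>0$.

\begin{prop}\label{p:model}
Let $\h^{-\eps}\le R\le\h^{-1/4+2\eps}$. There is a unit vector $\Psi\in L^2(X\times\fn)$, with partial Fourier transform $\hat\Psi(z,\xi)$, such that the following holds up to $o(1)$ in total variation. Under $|\Psi|^2$, we have $|x|\le R\h^{-\eps}$, and $zu_{\sqrt\h x}$ has law $m_\sigma$ with $\sigma_1=\sigma_2=\sqrt\h/R$. Under $|\hat\Psi|^2$, we have $|\xi|\le R\h^{-\eps}$, and $zu_{\sqrt\h\xi}$ has law $m_\sigma$ with $\sigma_1=\sigma_2=\sqrt\h R$.
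\end{prop}
\begin{proof}
Let $\gamma_R$ be the normalized Gaussian of width $R$, and write $\iota_0\phi=\iota\phi_{\sqrt\h}$. Put
$$\Psi(z,x)=\gamma_R(x)\,\overline{\iota_0\big(\gamma_{1/R}(\cdot-x)\big)(z)}.$$
For $|x|=O(R)$, translation by $x$ acts on $\gamma_{1/R}$ like $\pi(u_{\sqrt\h x})$, up to $O(\sqrt\h R)$. This gives the first claim.

Replacing the kernel $\gamma_R(x)\gamma_{1/R}(y-x)$ by $\gamma_R(y)\gamma_{1/R}(y-x)$ costs $o(1)$ in $L^2$. Hence
$$\hat\Psi(z,\xi)=\gamma_R(\xi)\overline{\iota_0(e^{iy\cdot\xi}\gamma_R)(z)}+o(1).$$
By \eqref{e:phase}, multiplication by $e^{iy\cdot\xi}$ acts on $\gamma_R$ like $\pi(u_{\sqrt\h\xi})$ when $|\xi|=O(R)$. The error is $O(\sqrt\h R+\h R^4)=o(1)$.
\end{proof}

Except in Lemma \ref{l:deep}, we take $R=\h^{-1/4+2\eps}$. For $|x|,|\xi|\le\h^{-1/4+\eps}$, put
$$Z^+(x)=zu_{\sqrt\h x}a_{T/4},\qquad Z^-(\xi)=zu_{\sqrt\h\xi}a_{-T/4}.$$
For a function $f$ on $X$, let $f^+$ be multiplication by $f(Z^+(x))$, and let $f^-$ be the Fourier multiplier $f(Z^-(\xi))$. Both are cut off to the range just given. For a set $B$ we write $B^\pm=(1_B)^\pm$. The law $m^\pm$ of $Z^\pm$ is $m_\sigma+o(1)$, where
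\begin{equation}\label{e:scales}
\sigma_{\pm1}=\h^{1/2-2\eps},\qquad\sigma_{\pm2}=\h^{1/4-2\eps},\qquad\sigma_{\mp1},\sigma_{\mp2}\le\h^{1/2}.
\end{equation}
In particular $m^\pm\to\nu$. The group law of $\exp\fn$ gives
\begin{equation}\label{e:shift}
Z^+(x+(w,s))=Z^+(x)\,u_{(\h^{1/4}w,\ s+O(\h^{1/4+\eps}|w|))},
\end{equation}
together with the mirror formula.

\subsection{Reduction to the fast variables}
Write $\sN(A,A')=\|1_A\mathcal F^{-1}1_{A'}\|$, where $\mathcal F$ is the Fourier transform. Let $\mathsf E(A)$ be the measure of the set of $(x_1,x_2,x_3)\in A^3$ with $x_1+x_2-x_3\in A$.

\begin{lemm}\label{l:reduce}
Let $I=[t_1,t_2]\subset[-T/10,T/10]$ have length $\ell$. Let $\delta_\pm\le\h^{1/10}$ with $\delta_+\delta_-\ge\h^{1/2}e^\ell$. Given $B,B'\subset X$, thicken them to
\begin{gather*}
\tilde B=Ba_{t_2}\{u_{(w,s)}:|w|\le C\delta_+,\ |s|\le C\}a_{-t_2},\\
\tilde B'=B'a_{t_1}\{u_{(\omega,\eta)}:|\omega|\le C\delta_-,\ |\eta|\le C\}a_{-t_1}.
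\end{gather*}
Then $\|B^+B'^-\|\le C\sup_{z,z'}\sN(A,A')$, where
$$A=\{|s|\le e^{-2t_1}:zu_s\in\tilde B\},\qquad A'=\{|\eta|\le e^{2t_2}:z'u_\eta\in\tilde B'\}.$$
Let $\mathsf p(A),\mathsf p(A')$ be the proportions of these sets in their balls, and put $\mathsf e(A)=e^{6pt_1}\mathsf E(A)\le C\mathsf p(A)^3$. Then
\begin{equation}\label{e:master}
\|B^+B'^-\|^8\le Ce^{6p\ell}\sup\mathsf e(A)\,\mathsf p(A')^3.
\end{equation}
\end{lemm}
\begin{proof}
Apply Lemma \ref{l:fourier}(a) with slow sides $\delta_+\h^{-1/4}e^{-t_2}$ and fast sides $e^{-2t_2}$. This thickens the position set and confines the momentum set to a dual box. Replace the momentum set by the preimage of its projection to $\fg_{-2}$. The operator now acts for each $w$ separately. Apply the mirror of Lemma \ref{l:fourier}(a) in the fast variable, with sides $e^{2t_1}$. By \eqref{e:shift}, all these enlargements stay within $\tilde B$ and $\tilde B'$. Finally, \eqref{e:master} follows from Lemma \ref{l:fourier}(c).
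\end{proof}

\section{Proof of Theorems \ref{t:support}--\ref{t:escape}: reduction to excursions}\label{s:one}

Suppose that one of these theorems fails. Let $\cK\subset X$ be the preimage of $\supp\mu$, so that $\supp\nu\subset\cK$. There are three cases.
\begin{itemize}
\item $M$ is compact and $\cK\ne X$. Let $Z$ be the union of the $Z_N\subset\cK$, and put $\cG=\cK\setminus Z$.
\item $M$ is compact and $Z=\bigcup_NZ_N$ carries $\nu$. Put $\cG=\emptyset$.
\item $M$ is not compact, and either $\cK=\emptyset$, or $M$ is a surface and $\cK\ne X$. Put $Z=\emptyset$ and $\cG=\cK$.
\end{itemize}
Let $\cP$ be the union of the partial $Z_N\subset Z$. The witnesses are the cusps, or the sheets of finitely many full $Z_N\subset Z$. For small $\theta>0$, put
$$F=\{\exists V:\ \rho\le\theta^2,\ \rho_+\le\theta\rho_-\},\qquad S=\{\exists V:\ \rho\le\theta^2,\ \rho_-\le\theta\rho_+\}.$$
These are the first and second halves of the excursions. For sheets we also require $\rho\ge\h^{1/2-3\eps}$. By \eqref{e:scales}, $F$ and $S$ can then be transferred between $m$ and $m^\pm$.

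A quantity is \emph{negligible} if it tends to zero when we let, in this order, $\h\to0$, $\theta\to0$, $\eps\to0$, and $\cV$ exhaust the possible witnesses. We write $\approx$ for equality up to a negligible term. For a fixed Borel set $B$, put $\Psi_B^\pm=\chi_\h^\pm\Psi$, where $\chi_\h\in C_c(X;[0,1])$ tends slowly to $1_B$ in $L^2(\nu)$. Then
$$\|\Psi_B^\pm-\chi^\pm\Psi\|\to\|1_B-\chi\|_{L^2(\nu)}\qquad\text{for all }\chi\in C_c(X).$$
So in estimating $\Psi_B^\pm$ we may replace $B$ by an arbitrarily small neighbourhood of a compact subset of almost full measure.

\subsection{Very deep excursions}
\begin{lemm}\label{l:deep}
Let $j=1$ if $N$ is full and $j=2$ if $N$ is partial. The $m$-probability that $\rho\le\h^{1/(2j)-3\eps}$ for some sheet of $N$ is at most $C_N\eps+o(1)$.
\end{lemm}
\begin{proof}
Use Proposition \ref{p:model} with $R=\h^{-5\eps}$. Let $\cC$ be the set of $z$ with $\rho\le\h^{1/(2j)-8\eps}$ for some sheet, and choose one such sheet for each $z$. By transfer, our probability is at most $\|1_\cC\Psi\|^2+o(1)$. For $z\in\cC$,
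$$r_j(zu_{\sqrt\h x})=r_j(z)+\sqrt\h P_jx+O(\h^{2/3}),$$
and similarly for $r_{-j}(zu_{\sqrt\h\xi})$. So the conditions $\rho_\pm\le\h^{1/(2j)+\eps}$ confine the dual variables $P_jx$ and $P_{-j}\xi$ to balls of radius $2\h^\eps$. The two corresponding projections are almost orthogonal. Hence one of the conditions fails with probability at least $\frac12\|1_\cC\Psi\|^2-o(1)$. By symmetry, say it is the one on $\rho_+$.

Flowing these points for a time $t\in[T/10,T/5]$ gives
$$\h^{\eps}\le e^{-t}\h^{-1/(2j)}\rho\le\h^{-9\eps}.$$
This event is resolved at the new scale and for $m$; when $j=1$ we use \eqref{e:linear}. So it has $m$-probability at least $\frac12\|1_\cC\Psi\|^2-o(1)$, for every such $t$. But a given point belongs to it only for a proportion $O(\eps)$ of the values of $t$.
\end{proof}

An orbit segment of length $D_0$ spends a time $O(|\log\theta|)$ in the set where some witness has $D_V\ge D_0$ and $\theta\le\rho_+/\rho_-\le1/\theta$. By \eqref{e:flow}, transfer and Lemma \ref{l:deep}, this set has $m$-measure at most
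\begin{equation}\label{e:margin}
C_\cV(|\log\theta|/D_0+\eps)+o(1).
\end{equation}
It follows that $F\cup S$ carries all but a negligible part of the mass that converges to $Z\setminus\cP$ or escapes to infinity.

\subsection{Orthogonality}
\begin{lemm}\label{l:atomic}
For small $\h$ and every $B\subset X$,
$$\|B^+S^-\|^2\le C\sup_z|\{|s|\le1:\dist(zu_s,B)\le C\theta\}|.$$
Moreover $\|F^+S^-\|^2\le C\theta$.
\end{lemm}
\begin{proof}
Apply Lemma \ref{l:fourier}(a) in the fast variable only. It thickens $B$ by $\theta$ and confines $\eta$ to a ball of radius $1/\theta$. By \eqref{e:W} and \eqref{e:shift}, boundedly many witnesses occur there, so we may fix one. For a cusp, \eqref{e:cusp} confines $\eta$ to a bounded ball. Lemma \ref{l:fourier}(b) then gives the first estimate, and \eqref{e:W} gives the second.

Now let the witness be a sheet, with data $r'_1,P'_{-1},\fr'_1$ at one point of the momentum set. By \eqref{e:linear} and \eqref{e:slow}, the difference $(\omega,\eta)$ of two points of this set satisfies
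\begin{equation}\label{e:plane}
\big|\Lambda'P'_{-1}\omega+[r'_1,\eta]/|r_1'|\big|\le C\theta,\qquad\Lambda'=\h^{1/4}/|r'_1|\le\h^{-1/4+3\eps}.
\end{equation}
Pairing with $\tau\in\fr_1'$ shows that Lemma \ref{l:fourier}(b) applies with
$$e(\tau)=(\Lambda'\tau,s(\tau)),\qquad s(\tau)=c[\tau,r'_1]/|r'_1|.$$
The space $\fr_1'$ is stable under the $J_s$. So by \eqref{e:Htype} the map $\tau\mapsto s(\tau)$ is onto, with bounded right inverse. By \eqref{e:shift}, $Z^+(x+e(\tau))$ is within $O(\h^{3\eps})$ of $Z^+(x)u_{s(\tau)}$. This proves the first estimate.

For $B=F$, fix one of the boundedly many witnesses met as $\tau$ varies. By the mirror of \eqref{e:plane}, the difference $\tau$ of two admissible parameters satisfies $|\mathcal L\tau|\le C\theta$, where
$$\mathcal L\tau=\Lambda\Lambda'P_1\tau+[r_{-1},s(\tau)]/|r_{-1}|.$$
It is enough to show that $\|\mathcal L\|\ge c$. Take $\tau_0=r_1'/|r_1'|$ and $\tau_1=J_s\tau_0$, normalized to have length one. Then $s(\tau_0)=0$ and $|s(\tau_1)|\asymp1$. Also $|P_1\tau_1|=|P_1\tau_0|$, since $P_1$ commutes with $J_s$. Hence $|\mathcal L\tau_1|\ge c-|\mathcal L\tau_0|$.
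\end{proof}

\begin{lemm}\label{l:GP}
$\langle\Psi_\cG^+,\Psi_\cP^-\rangle\to0$.
\end{lemm}
\begin{proof}
Replace $\cP$ by finitely many $Z_N$, and $\cG$ by a compact subset. By Lemma \ref{l:ratner} and compactness, a small neighbourhood $B$ of this subset meets every fast unit segment in a set of arbitrarily small measure. Apply Lemma \ref{l:reduce} with $I=[0,\ell]$, where $\ell$ is fixed and large, and with $B'$ a very small neighbourhood of the $Z_N$.

At time $\ell$, all the sheets relevant to $A'$ are near one point, so their number is bounded independently of $\ell$. By Lemma \ref{l:partial}(a), $A'$ lies in boundedly many slabs of bounded width. Apply Lemma \ref{l:fourier}(b) along their normal lines.
\end{proof}

\begin{lemm}\label{l:GG}
$\langle\Psi_\cG^+,\Psi_\cG^-\rangle\to0$.
\end{lemm}
\begin{proof}
Let $\cG_+$ be the set of $z$ such that $zu_s\notin\cK$ for some $s$. By Lemma \ref{l:sparse}, there is a $\sigma$-compact set $\cG_-$, invariant under $a_t$ and the $u_\eta$, which contains almost all of $\cG$, and such that $\{\eta:zu_\eta\in\cK\}$ is a set of uniqueness for every $z\in\cG_-$.

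For $\phi\in\mathcal S(\fg_2)$, let $W_\phi(z,x,\xi)$ be the windowed Fourier transform of $\Psi(z,\cdot)$ with window $\gamma(w)\phi(s)$. Let $J_\phi$ be a vague limit of the image of $|W_\phi|^2$ under $(Z^+,Z^-)$. Put $\mathsf H=(1+|s|^2-\Delta_s)^p$. Its inverse is Hilbert--Schmidt, so $|W_\phi|\le\|\mathsf H\phi\|\,W_*$ for a function $W_*$ with $\|W_*\|_{L^2}\le C$. Let $J_*$ be the finite measure obtained in the same way from $W_*$.

We claim that $J_\gamma(\cG_+\times\cG_-)=0$. Fix $(z^+,z^-)$ in this set and $\delta>0$. By Hahn--Banach and the uniqueness property, $\gamma=\phi_1+\phi_2+\phi_3$, where
$$\phi_1\in C_c^\infty(\{s:z^+u_s\notin\cK\}),\qquad\hat\phi_2\in C_c^\infty(\{\eta:z^-u_\eta\notin\cK\}),\qquad\|\mathsf H\phi_3\|\le\delta.$$
By Plancherel, \eqref{e:shift} and $m^\pm\to\nu$, the measures $J_{\phi_1}$ and $J_{\phi_2}$ vanish near $(z^+,z^-)$. So $J_\gamma\le3\delta^2J_*$ there. Since $\delta$ is arbitrary, the claim follows.

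Let $\chi\in C_c^\infty(X;[0,1])$ be within $\delta$ of $1_\cG$ in $L^2(\nu)$. The same is true of $\chi_t=\chi(\cdot\,a_t)$. For large $t$, the functions $\chi_{-t}(Z^+(x))$ and $\chi_t(Z^-(\xi))$ vary by $O(e^{-2t})+o(1)$ on unit balls. Hence
$$\limsup|\langle\chi_{-t}^+\Psi,\chi_t^-\Psi\rangle|\le J_\gamma(\chi_{-t}\otimes\chi_t)+O(e^{-2t}).$$
The marginals of $J_\gamma$ are at most the Gaussian averages of $\nu$ along $u_s$ and along $u_\eta$. By the claim and the invariance of $\cG_\pm$, the right side is at most $2\delta+O(e^{-2t})$.
\end{proof}

\begin{prop}\label{p:count}
We have $\nu(\cG)=0$, $m(F\cap S)\approx0$ and
\begin{equation}\label{e:split}
\Psi\approx\Psi_\cP^++F^+\Psi+S^-\Psi\approx\Psi^-_\cP+F^+\Psi+S^-\Psi.
\end{equation}
\end{prop}
\begin{proof}
Put
$$\Phi^+=\Psi^+_{\cG\cup\cP}+F^+(\Psi-\Psi^+_{\cG\cup\cP}),\qquad\Phi^-=\Psi^-_\cG+S^-\Psi.$$
These are approximate orthogonal projections of $\Psi$. Compact subsets of $\cG$, and the partial $Z_N$, meet each fast orbit in a null set. So the three preceding lemmas and their mirrors give $\langle\Phi^+,\Phi^-\rangle\approx0$. Thus
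$$\|\Psi-\Phi^+-\Phi^-\|^2\approx1-\|\Phi^+\|^2-\|\Phi^-\|^2.$$
After transfer to $m$, the events $\cG\cup\cP\cup F$ and $S$ already cover almost everything. Hence $\nu(\cG)$, $m(F\cap S)$ and the mass of $S$ near $\cP$ are negligible. The same holds for $m^\pm$, and \eqref{e:split} follows from this and the mirror argument.
\end{proof}

\subsection{Partial submanifolds}
\begin{prop}\label{p:partial}
$\nu(\cP)=0$.
\end{prop}
\begin{proof}
Fix finitely many partial $Z_N\subset\cP$, and write $\tau_\pm=-\log\rho_\pm$. The orbit entered the tube of the sheet a time $\tau_-$ ago, and leaves it after a time $\tau_+$. The conditions below are required for some sheet. There is $C_1$ such that for $\ell\le T/100$,
\begin{equation}\label{e:curved}
\big\|\{0\le\tau_-\le\ell/C_1,\ \tau_+\ge\ell\}^+\,\{\tau_-\ge0,\ \tau_+\ge7\ell\}^-\big\|\le Ce^{-c\ell}.
\end{equation}
To see this, use Lemma \ref{l:reduce} with $I=[0,\ell]$. By Lemma \ref{l:partial}, $A'$ lies in boundedly many slabs, and $A$ meets each line in measure $O(e^{-c\ell})$. Lemma \ref{l:fourier}(b) concludes. The estimate and its mirror also hold after a time shift of at most $T/20$.

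For dyadic $\alpha$ between $\alpha_0$ and $T/(10^3C_1)$, put
$$E_\alpha=\{\alpha\le\tau_-\le2\alpha,\ \tau_+\ge14C_1\alpha\}.$$
Let $E=\bigcup E_\alpha$ and $B=\{\tau_-,\tau_+\ge\alpha_0\}$. Choose a sheet for each point, so that the pieces used below are disjoint. Consider a point of $E_\alpha$ and a point of $B$, the latter with exit time $\tau_+'$. If $\tau_+'\ge14C_1\alpha$, then \eqref{e:curved} applies with $\ell=2C_1\alpha$. Otherwise its mirror applies at time $k=\lfloor\tau_+'\rfloor$, with $\ell=k/7$. Summing over $\alpha$ in the first case and over $k$ in the second gives $\|E^+B^-\|\le Ce^{-c\alpha_0}$.

For large $\alpha_0$, the set $E$ lies in a small neighbourhood of the chosen $Z_N$. We may assume that these carry almost all of $\cP$. By \eqref{e:split},
$$E^+\Psi\approx E^+\Psi_\cP^+\approx E^+\Psi_\cP^-\approx E^+B^-\Psi_\cP^-.$$
Hence $\limsup_\h m(E)\to0$ as $\alpha_0\to\infty$.

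Fix $\eps$, and let $\alpha$ be large and dyadic. The event
$$\{\tau_+\ge1,\ \alpha\le\tau_-\le\min(2\alpha,(\tfrac14-3\eps)T)\}$$
is covered by $O_\eps(1)$ forward translates of $E_{\alpha'}$, where $\alpha/\alpha'$ is a large constant depending on $\eps$. The times used are at most $(\frac14-3\eps)T$, so $E_{\alpha'}$ is resolved for the translated measures. Summing over $\alpha$, we find that the mass of
$$\{\tau_+\ge1,\ \alpha_1\le\tau_-\le(\tfrac14-3\eps)T\}$$
tends to zero as $\h\to0$ and then $\alpha_1\to\infty$. So does the mass of its mirror. Lemma \ref{l:deep} now gives $\nu(Z_N)\le C_N\eps$.
\end{proof}

If $M$ is compact and real hyperbolic, there are no full submanifolds and we have reached a contradiction. In general we now have $\Psi\approx F^+\Psi+S^-\Psi$.

\subsection{The depth of the excursions}
\begin{lemm}\label{l:depth}
For each $\delta>0$, we have $m\{D\ge(\frac14+\delta)T\}\approx0$.
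\end{lemm}
\begin{proof}
Let $\cC$ be the set of $z$ with $\rho\le\h^{1/4+\eps/2}$ for some witness. For cusps, require also $|\log(\rho_+/\rho_-)|\le\eps T/2$. If $z\in\cC$, then $Z^+\in S$ and $Z^-\in F$, apart from the events of Lemma \ref{l:deep}. Since $F\cap S$ is negligible,
$$1_\cC\Psi\approx1_\cC F^+\Psi+1_\cC S^-\Psi\approx0.$$
For sheets, a transfer finishes the proof.

For cusps, we have shown that $m(\cC)\to0$ for each fixed $\eps$. Consider the event
$$\{\rho_+\le\h^{\eps/4}\rho_-,\ D\ge\tau T\},\qquad\tau\ge\tfrac14+\eps.$$
Flowing for a time $\eps T/8$ sends it into $\cC$ or into the same event with $\tau+\eps/8$. By iteration and symmetry, it suffices to show that $m\{D\ge2T\}\to0$. The function $\iota\gamma_{\sqrt\h}$ is cuspidal, and its gradient has norm $O(1/\h)$. The closed horospheres at depth $D$ have diameter $O(e^{-D})$. So the Poincar\'e inequality gives $m\{D\ge2T\}=O(\h^2)$.
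\end{proof}

\section{Proof of Theorems \ref{t:support}--\ref{t:escape}: the critical case}\label{s:two}

Call a point \emph{bad} if $D\le D_0$, or if it has one ascending and one descending witness, both of depth at least $D_0$. Let $\cV$ and $D_0$ grow slowly as $\h\to0$. By Section \ref{s:one} and \eqref{e:margin}, we can arrange the following.
\begin{itemize}
\item The multiplicity constants of \S\ref{s:witness} are $e^{o(D_0)}$.
\item With $m$-probability $1-o(1)$, a point is not bad and satisfies $D_0\ll D\le(\frac14+o(1))T$.
\end{itemize}
Only these facts are needed from now on. We take $\eps=10^{-3}$ in Proposition \ref{p:model}. We also fix $\beta=10^{-3}/p$ and a small constant $\kappa\ll\beta$. In the exponents $C\kappa L$ below, $C$ depends only on $p$.

\subsection{Typical orbits}
Write $D(t)=D(za_t)$, and $\delta_ID=D(t_2)-D(t_1)$ for $I=[t_1,t_2]$. The events above remain resolved at times $|t|\le T/5$. We use stationarity, with the maximal inequality for $\ell\le T/10$ and Fubini's theorem for larger $\ell$. With probability $1-o(1)$ we obtain:
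\begin{itemize}
\item[(T1)] $D(0)\gg D_0$, and $D(t)\le(\frac14+o(1))T$ for $|t|\le T/5$. Uniformly in $\ell\le T/5$, the bad times in $[-\ell,\ell]$ have measure $o(\ell)$.
\end{itemize}
At times that are not bad, $D$ has the same slope as each $D_V\ge D_0$. Therefore
\begin{equation}\label{e:parallel}
D-D_V\text{ is constant up to }o(\ell)+O(D_0)\text{ on }[-\ell,\ell]\cap\{D_V\ge0\}.
\end{equation}

Along a subsequence, one of two cases occurs.

\emph{Case I: $D/T\to0$ in probability.} The \emph{lengths} are then the numbers $L\in(1+\kappa)^{\mathbb N}$ in a range $D_0\ll L\ll T$ which contains the depth with probability $1-o(1)$.

\emph{Case II: $D/T$ has a limit law whose support has maximum $\lambda_*\in(0,\frac14]$.} The only length is then $L=\lambda_*T$.

Let $E_L$ be the event that $D\le(1+3\kappa)L$ and that some witness has $|\log\rho_\pm+L|\le2\kappa L$ for both signs. It says that we are near the top of an excursion of depth $L$.

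\begin{lemm}\label{l:typical}
We have $\liminf m(\bigcup_LE_L)>0$. Moreover, the following holds with probability $1-o(1)$.
\begin{itemize}
\item[(T2)] In Case I, there are times $t_\pm$ with $4D(0)\le\pm t_\pm\le C_1D(0)$ and $D(t_\pm)\le\kappa D(0)$. Here $C_1\to\infty$ as slowly as we like. In Case II, for $r\le T/100$, the times $|t|\le T/10$ with $D(t)\ge T/4-r$ lie in an interval of length $4r+o(T)$.
\end{itemize}
\end{lemm}
\begin{proof}
In Case II, the event $D\ge(1-\kappa/4)L$ has probability bounded below, while typically $D(t)\le(1+o(1))L$ for $|t|\le T/5$. These two facts imply $E_L$. Property (T2) follows from (T1) and \eqref{e:parallel}.

In Case I, take a time at which (T1) holds, and a witness realizing $D$ at that time. By \eqref{e:parallel}, $D$ follows $D_V$ along its whole excursion. So a proportion $c\kappa$ of this excursion lies in $\bigcup E_L$. Vitali's covering lemma and stationarity give the first claim.

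Suppose that $t_+$ does not exist. By \eqref{e:parallel}, the witness realizing $D$ at time $4D(0)$ is still present at time $C_1D(0)$. Hence, for $r=C_1D(0)/3$ and $\delta=12/C_1$,
$$D(0)\le\delta r,\qquad D(t)\ge t-\delta r\quad(0\le t\le r).$$
Consider all the times on an orbit that have this property with $r$ of a given dyadic size. Two of them at distance at most $r/2$ are within $O(\delta r)$ of each other. Each is followed by an interval of length $r/2$ on which $D\asymp r$. Summing over the dyadic sizes, such times have density $O(\delta)$. The case of $t_-$ is the mirror.
\end{proof}

We call a point \emph{typical} if it satisfies (T2) and the parts of (T1) that concern $D$ on $[-T/10,T/10]$. In Case I we add $D=o(T)$ on this interval, and in Case II we add $D(0)\le2L$. By \eqref{e:scales}, typical points also have probability $1-o(1)$ under $m^\pm$.

\subsection{The volume bound}
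The next lemma is a Margulis inequality, in the sense of \cite{EMM}, at the critical exponent.

\begin{lemm}\label{l:volume}
Let $\ell\gg D_0$. Consider the $|s|\le1$ such that the orbit of $zu_s$ satisfies $D(\ell)-D(0)\ge\sigma$, and has $D\le D_0/2$ only for a time $o(\ell)$ in $[0,\ell]$. Their measure is at most $e^{-p(\ell+\sigma)+o(\ell)}$.
\end{lemm}
\begin{proof}
Let $t=D_0/8$. By \eqref{e:W}, each witness satisfies
$$\int_{|s|\le1}\rho(gu_sa_t)^{-p}\,ds\le Cte^{-pt}\rho(g)^{-p}.$$
Only $e^{o(t)}$ witnesses reach depth $t$ at one of the points $gu_sa_t$. Define the weight $\varpi=\exp(-2p\min(t,(2t-D)_+))$. It equals $e^{-2pt}$ where $D\le t$, and $1$ where $D\ge2t$. Then
$$\int_{|s|\le1}(\varpi e^{pD})(zu_sa_t)\,ds\le e^{-pt+o(t)}e^{pD(z)}.$$
On balls of radius $e^{-2kt}$, the first $k$ weights are constant up to bounded factors, so we can iterate this inequality $\ell/t$ times. On our set, the product of the weights is $e^{-o(\ell)}$. Chebyshev's inequality concludes.
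\end{proof}

\begin{lemm}\label{l:conflict}
Fix $\kappa'>0$. Let $L\gg D_0$ and $I\subset[-C_1L,C_1L]\cap[-T/10,T/10]$, with $L$ the unique length in Case II. Let $B,B'$ consist of typical points. If $\delta_ID\ge\sigma+\kappa'L$ on $B$ and $\delta_ID\le\sigma$ on $B'$, then $\|B^+B'^-\|\le e^{-cL}$.
\end{lemm}
\begin{proof}
Suppose that $\delta_\pm$ can be chosen in Lemma \ref{l:reduce} with $\delta_+\ll e^{-D(t_2)}$ on $B$ and $\delta_-\ll e^{-D(t_1)}$ on $B'$. The thickenings then change $D$ by $O(1)$ on $I$. Lemma \ref{l:volume} and its mirror give
$$\mathsf p(A)\le e^{-p(\ell+\sigma+\kappa'L)+o(L)},\qquad\mathsf p(A')\le e^{-p(\ell-\sigma)+o(L)},$$
and \eqref{e:master} concludes. In Case I, we can take $\delta_\pm=\h^{1/10}$.

In Case II, cut $I$ into equal intervals of length about $\eps_1T$ and at most $\eps_1T$, where $\eps_1\ll\kappa'\lambda_*$. Split $B$ and $B'$ into boundedly many pieces, according to the graph of $D/T$ rounded to a much finer precision. By (T2), only $O(1)$ intervals contain a time with $D\ge(\frac14-\eps_1)T$. So for each pair of pieces, some other interval still has an excess $c\eps_1T$ of increment. Use this interval, with $\delta_\pm=\h^{1/4-\eps_1/2}$.
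\end{proof}

Thus the depth cannot grow faster near time $T/4$ than near time $-T/4$. We deduce that it evolves in the same way at both times.

\begin{lemm}\label{l:match}
Let $B_j$ be disjoint sets of typical points, each attached to a length $L_j$, with boundedly many $j$ for each length. Suppose that on $B_j$
$$L_j/5\le D(0)\le2L_j,\qquad|\delta_{I_j}D-\sigma_j|\le C\kappa L_j,$$
where $I_j\subset[-L_j/3,L_j/3]$. Let $B_j^*$ be the set of typical points with
$$D(0)\le4L_j,\qquad|\delta_{I_j}D-\sigma_j|\le(C+10)\kappa L_j.$$
If $\|B_j^+(B_j^*)^-\|\le e^{-cL_j}$ for all $j$, then $m^+(\bigcup B_j)\to0$. The mirror statement also holds.
\end{lemm}
\begin{proof}
It suffices to prove that $\sum_jB_j^+(1-(B_j^*)^-)\Psi\to0$.

In Case II, the laws of $\delta_{I_j}D/L$ under $m^+$ and $m^-$ have a common limit along a subsequence. Let $\sigma$ be a point that is not an atom of this limit. Put $P=\{\delta_{I_j}D>\sigma L\}^+$ and $Q=\{\delta_{I_j}D>\sigma L\}^-$. Lemma \ref{l:conflict} gives $\langle P\Psi,(1-Q)\Psi\rangle\to0$. Since $\|P\Psi\|-\|Q\Psi\|\to0$, we get $P\Psi-Q\Psi\to0$. Use this for two values of $\sigma$, one on each side of $\sigma_j/L$.

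In Case I, take two typical points with depth functions $D$ and $D'$, and put $L^*=\max(D(0),D'(0))$. Suppose that
\begin{equation}\label{e:mono}
\delta_ID\le\delta_ID'+\kappa L^*\qquad\text{for all }I\subset[-C_1L^*,C_1L^*].
\end{equation}
Take $I=[t_-,t]$ and then $I=[t,t'_+]$, with the times given by (T2). Since depths are nonnegative, we obtain $|D-D'|\le2\kappa L^*$ on $[t_-,t'_+]$. Hence \eqref{e:mono} fails whenever the first point is in $B_j$ and the second is not in $B_j^*$.

Group these pairs by the dyadic size of $L^*$, and then by the graphs of $D/L^*$ and $D'/L^*$ rounded to precision $\kappa/10$. For each dyadic size, this writes the relevant operator as a sum of $e^{O(C_1/\kappa)}$ products covered by Lemma \ref{l:conflict}. The total norm is at most $\sum_{L^*\gg D_0}e^{O(C_1/\kappa)-cL^*}=o(1)$.
\end{proof}

\subsection{Additive energy}
We now gain over the volume bound at the end of an excursion. Fix a length $L$ and a number $d\in\kappa L\mathbb N\cap[0,\beta L]$. Let $B_{L,d}$ be the set of $z$ such that $D(0)\le C\kappa L$, $D(\beta L)\ge d$, and $D\le D_0$ only for a time $o(L)$ in $[0,\beta L]$. Put $\varrho=Ce^{-2\beta L}$. By Lemma \ref{l:volume}, the $3\varrho$-neighbourhood of $B_{L,d}$ meets each ball $\{zu_s:|s|\le1\}$ in measure at most
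$$\sv=e^{-p(\beta L+d)+C\kappa L}\in[e^{-2p\beta L},e^{-\beta L/2}].$$
Choose $b:X\to[0,1]$ with $|\nabla b|\le C/\varrho$, equal to $1$ on the $\varrho$-neighbourhood of $B_{L,d}$ and supported in its $2\varrho$-neighbourhood. With $x_4=x_1+x_2-x_3$, put
$$\cE(z)=\int_{\fg_2^3}\prod_{i=1}^41_{|x_i|\le2}\,b(zu_{e^Lx_i})\,dx_1dx_2dx_3.$$
Conjugating by $u_{e^Lx_i}$, and changing variables in the case of $\nabla_2$, we find
\begin{equation}\label{e:lip}
|\nabla_{-2}\cE|\le Ce^{2L}/\varrho,\quad|\nabla_{-1}\cE|\le Ce^L/\varrho,\quad|\nabla_0\cE|\le Ce^L/\varrho,\quad|\nabla_1\cE|\le C/\varrho,\quad|\nabla_2\cE|\le Ce^{-L}.
\end{equation}

\begin{lemm}\label{l:energy}
There is $c_0\in(0,\frac12)$, depending only on $p$, such that for every $z$,
$$\int_{|\eta|\le1}\cE(zu_\eta a_L)\,d\eta\le C\sv^{3+2c_0}.$$
\end{lemm}
\begin{proof}
Put $z'=za_L$ and $\vartheta=e^{-L}\eta$. Let $A_0$ be the set of $|y|\le3$ such that $z'u_{e^Ly}$ is in the $3\varrho$-neighbourhood of $B_{L,d}$. It has density at most $C\sv$ in every cube of side $e^{-L}$. The M\"obius action of $H$ gives
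$$zu_\eta a_Lu_{e^Lx}=z'u_{e^Ly}(1+O(e^{-L})),\qquad y=x+Q_\vartheta(x,x)+O(|\vartheta|^2),$$
where $Q_\vartheta(x,x')=\pm\frac12[[\vartheta,x],x']$ is symmetric. So the integrand of $\cE$ vanishes unless all four $y_i$ lie in $A_0$.

Use $y_1,y_2,y_3$ as variables. Then
$$y_4=y_1+y_2-y_3+2Q_\vartheta(y_1-y_3,y_2-y_3)+O(|\vartheta|^2),$$
and this expansion can be differentiated in $\vartheta$. The determinant of $\vartheta\mapsto Q_\vartheta(x,x')$ is a polynomial in $(x,x')$. It is nonzero when $x=x'\ne0$.

The triples where this determinant is at most $\sv^{1/2}$ are covered by cubes of side $e^{-L}$ and total volume $O(\sv^c)$. They contribute $O(\sv^{3+c})$. For the other triples, $\vartheta\mapsto y_4$ is injective, has Jacobian at least $c\sv^{1/2}$, and takes its values in a ball of radius $Ce^{-L}$. So $y_4\in A_0$ for a proportion $O(\sv^{1/2})$ of the $\eta$. These triples contribute $O(\sv^{7/2})$.
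\end{proof}

\subsection{The conclusion}
Call $z\in E_L$ \emph{exceptional} if $\cE(za_L)\ge\sv^{3+c_0}$ for some $d$. Note that $\sv^{3+c_0}\ge e^{-7p\beta L}$. We show that both the exceptional and the other points have mass $o(1)$, which contradicts Lemma \ref{l:typical}. All transfers below are justified by \eqref{e:scales}, \eqref{e:lip} and $L\le T/4$. There are $O(\log T)$ lengths, so the errors in Lemma \ref{l:smooth} and \eqref{e:flow} add up to $o(1)$.

\emph{Exceptional points.} Let $I=[-5p\beta L,0]$, of length $\ell$. By \eqref{e:parallel}, the points of $E_L$ satisfying (T1) have $\delta_ID\ge\ell-C\kappa L$. Transfer the exceptional ones to $m^-$, and split them into disjoint sets $B_j$ according to $(L,d)$. Apply Lemma \ref{l:reduce} to $(B_j^*)^+B_j^-$, with $\delta_+=\h^{0.26}$ and $\delta_-=\h^{0.1}$.

Lemma \ref{l:volume} gives $\mathsf p(A)\le e^{-2p\ell+C\kappa L}$. By \eqref{e:lip}, we still have $\cE(\cdot\,a_L)\ge\frac14\sv^{3+c_0}$ on the thickening of $B_j$. So Lemma \ref{l:energy} gives $\mathsf p(A')\le C\sv^{c_0}$. By \eqref{e:master},
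$$\|(B_j^*)^+B_j^-\|^8\le e^{C\kappa L}\sv^{3c_0}\le e^{-cL},$$
provided $\kappa$ is small enough. Lemma \ref{l:match} shows that the exceptional points have mass $o(1)$.

\emph{The other points.} Flow the remaining points of $E_L$ for a time $3L/4$, and transfer them to $m$. They satisfy $L/5\le D(0)\le2L$, so the sets for different $L$ have bounded overlap. Discard the points where (T1) or (T2) fails. By \eqref{e:parallel},
$$|D(-L/4)-L/2|\le C\kappa L,\qquad D(L/4)\le C\kappa L.$$
Hence, for some $d$,
$$za_{L/4}\in B_{L,d},\qquad D(L/4+\beta L)\le d+C\kappa L,\qquad\cE(za_{L/4})\le2\sv^{3+c_0}.$$
Transfer these points to $m^+$, and split them into disjoint sets $B_j$ according to $(L,d)$. Take $I=[-L/4,L/4+\beta L]$, of length $\ell=L/2+\beta L\le0.14\,T$. On $B_j$ we have $|\delta_ID-(d-L/2)|\le C\kappa L$. Apply Lemma \ref{l:reduce} to $B_j^+(B_j^*)^-$, with $\delta_+=\h^{0.1}$ and $\delta_-=\h^{0.26}$.

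At time $L/4$, the set $A$ lies in a fast ball of radius $e^L$, and $b=1$ on it. Evaluating $\cE$ at one of its points and using \eqref{e:lip}, we get $\mathsf e(A)\le C\sv^{3+c_0}$. The mirror of Lemma \ref{l:volume} gives
$$e^{2p\ell}\mathsf p(A')\le e^{p(\ell+d-L/2)+C\kappa L}\le\sv^{-1}e^{C\kappa L}.$$
By \eqref{e:master},
$$\|B_j^+(B_j^*)^-\|^8\le e^{C\kappa L}\sv^{c_0}\le e^{-cL}.$$
Lemma \ref{l:match} shows that these points also have mass $o(1)$. This contradiction proves Theorems \ref{t:support}, \ref{t:geod} and \ref{t:escape}. The uniform bounds on eigenfunctions follow by contradiction, using unique continuation for the finitely many low eigenvalues. \qed

\appendix

\section{From full support to observability}\label{s:obs}

We follow the resolvent method of \cite{BZ}. For large $\tau$ we have
$$\|v\|\le C\|v\|_{L^2(\Omega)}+C\tau^{-1/2}\log\tau\,\|(\Delta+\tau)v\|.$$
Otherwise we would obtain a quasimode whose measure vanishes above $\Omega$, contrary to Theorem \ref{t:support}. Treating the other values of $\tau$ by the spectral theorem, we get, for every $\delta>0$ and all real $\tau$,
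$$\|v\|\le C\|v\|_{L^2(\Omega)}+\delta\|(\Delta+\tau)v\|+C_\delta\|v\|_{H^{-1}}.$$
Apply this to the Fourier transform in time of $\chi(t)e^{it\Delta/2}\psi$, where $\chi\in C_c^\infty(0,t_0/2)$ is nonzero. Integrate the square in $\tau$, and take $\delta\ll\|\chi\|/\|\chi'\|$. This gives the estimate of Theorem \ref{t:obs} at time $t_0/2$, with an additional term $C\|\psi\|_{H^{-1}}^2$. Lebeau's compactness and unique continuation argument removes this term at time $t_0$; see \cite{Le} or \cite[Appendix A]{AR}.

\section{Fourier estimates}\label{s:fourier}

\begin{lemm}\label{l:fourier}
{\rm(a)} Let $Q$ be a box centred at $0$, and $Q^*$ the dual box, a side $0$ being dual to an infinite side. Then $\sN(A,A')\le C\sup_\xi\sN(A+Q,A'\cap(\xi+Q^*))$.

{\rm(b)} Let $e$ be a linear map such that $|e(\tau)\cdot(\xi-\xi')|\le C|\tau|$ for all $\tau$ and all $\xi,\xi'\in A'$. Then $\sN(A,A')^2\le C'\sup_x|\{|\tau|\le1:x+e(\tau)\in A\}|$.

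{\rm(c)} $\sN(A,A')^8\le C\,\mathsf E(A)|A'|^3$.
\end{lemm}
\begin{proof}
Let $\hat f$ be supported in $A'$.

(a) Let $\chi$ be the convolution of $1_{A+Q}$ with a positive Schwartz probability density adapted to $Q$, whose spectrum lies in $Q^*$. Then $\chi\ge c1_A$. Split $f=\sum f_i$ according to a tiling by translates of $Q^*$. The functions $\chi f_i$ are almost orthogonal. Since $\chi$ is an average of translates of $1_{A+Q}$, each $\|\chi f_i\|$ is at most the supremum above times $\|f_i\|$.

(b) After a modulation, $f=\int k(\tau)f(\cdot-e(\tau))\,d\tau$ for a fixed Schwartz function $k$. Apply Cauchy--Schwarz and integrate over $A$.

(c) The Hilbert--Schmidt bound gives
$$\sN^4\le C\iint_{A'\times A'}|\widehat{1_A}(\xi-\xi')|^2\le C|A'|^{3/2}\|\widehat{1_A}\|_4^2,$$
and $\|\widehat{1_A}\|_4^4=c\,\mathsf E(A)$.
\end{proof}

Call a closed set $Y\subset\R^p$ a \emph{set of uniqueness} if no nonzero tempered distribution with spectrum in $Y$ vanishes on a ball. This property is invariant under translations and dilations.

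We use Cohen's form of the Beurling--Malliavin theorem \cite[Theorem 1.4]{Co}. Let $W\ge0$ vanish for $|\eta|\le2$ and satisfy $|\partial^aW|\le C\langle\eta\rangle^{1-|a|}$ for $|a|\le3$. Assume that
$$\int_0^\infty\sup_{|\eta|=r}\int_{1/2}^2W(t\eta)\,dt\,\frac{dr}{1+r^2}<\infty.$$
Then there are nonzero $\phi\in L^2$, with arbitrarily small support, such that $|\hat\phi|\le Ce^{-cW}$.

\begin{lemm}\label{l:sparse}
For $\nu$-almost every $z\in\cG$, the set $Y_z=\{\eta:zu_\eta\in\cK\}$ is a set of uniqueness.
\end{lemm}
\begin{proof}
Put
$$d_k(z)=\sup_{|e|=1}|\{0\le t\le16:\dist(te,Y_z)\le k^{-1/3}\}|.$$
By Lemma \ref{l:ratner} and compactness of the sphere, $d_k$ decreases to $0$ on $\cG$. Choose integers $k_{i+1}\ge2k_i$ with $\int_\cG d_{k_i}d\nu\le2^{-i}$, and set $\vartheta_k=1/k_{i+1}$ for $k_i\le k<k_{i+1}$. This sequence is nonincreasing, $\vartheta_k\le1/k$, and $\sum\vartheta_k=\infty$. By invariance of $\nu$, almost every $z\in\cG$ satisfies
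$$\sum_k\vartheta_kd_k(za_{t_k})<\infty,\qquad e^{2t_k}=2^k.$$
Note that $Y_{za_{t_k}}=2^{-k}Y_z$.

Let $Y'$ be the unit neighbourhood of $Y_z$. For large $k$, let $\chi_k$ be a cutoff at scale $\frac12k^{-1/3}2^k$, equal to $1$ on $Y'\cap\{2^k\le|\eta|\le2^{k+1}\}$. Then $W=\sum\vartheta_k2^k\chi_k$ satisfies Cohen's hypotheses.

Suppose that $f\neq0$ has spectrum in $Y_z$ and vanishes on a ball. Multiply $f$ by a Schwartz function with spectrum in the unit ball. Convolve the result with Cohen's function $\phi$ and with a Gevrey bump of small support. We obtain $f_1\ne0$, vanishing on a ball, such that
$$|\hat f_1(\eta)|\le C\exp(-c|\eta|\vartheta(|\eta|)-|\eta|^{1/2}),$$
where $\vartheta(r)=\vartheta_k$ for $2^k\le r<2^{k+1}$. Splitting the Fourier integral at $|\eta|=l^4$, we bound the derivatives of $f_1$ of order $l$ by $(Cl/\vartheta(l^4))^l$. Since $\sum_l\vartheta(l^4)/l=\infty$, the Denjoy--Carleman theorem gives $f_1=0$, a contradiction.
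\end{proof}

\end{document}
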